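\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Sobolev estimates for the Monge--Amp\`ere equation]{Sharp interior Sobolev estimates for the Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal integrability of the Hessian of convex solutions to $\lambda\le\det D^2u\le\Lambda$ in the plane. The Hessian is locally in weak $L^{p_*}$, where $p_*=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$, and it need not be in $L^{p_*}$. In every dimension, we show that the optimal exponent for strictly convex solutions is $(1+o(1))p_*$ as $\Lambda/\lambda\to1$. This is the asymptotically sharp form of Caffarelli's $W^{2,p}$ theorem. Both results come from a point-to-measure estimate for an associated nondivergence form equation, which we prove with no loss in the constant by sliding parabolas.
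\end{abstract}

\maketitle

\section{Introduction}

We determine the optimal interior Sobolev regularity of convex solutions to the Monge--Amp\`ere equation
\begin{equation}\label{eq:MA}
\lambda\le\det D^2u\le\Lambda\quad\hbox{in}~\Omega,\qquad 0<\lambda<\Lambda<\infty,
\end{equation}
in convex domains $\Omega\subset\R^n$. The answer is exact for $n=2$ and, for $n\ge3$, it is exact to leading order as $\Lambda/\lambda\to1$.

Bounds like \eqref{eq:MA}, with no continuity of the right hand side, are the natural assumption in optimal transport \cite{Caffarelli-maps} and in the semigeostrophic system \cite{ACDF}. The integrability of $D^2u$ also enters the estimates for the linearized Monge--Amp\`ere equation, see \cite{Le}.

Caffarelli \cite{Caffarelli-W2p} proved that, given $p<\infty$, strictly convex solutions are in $W^{2,p}_{\loc}$ if $\Lambda/\lambda$ is close enough to $1$. Wang \cite{Wang} showed that, given $p>1$, this fails if $\Lambda/\lambda$ is large. For arbitrary $\Lambda/\lambda$, De Philippis--Figalli \cite{DF} obtained $W^{2,1}_{\loc}$ regularity. De Philippis--Figalli--Savin \cite{DFS} and Schmidt \cite{Schmidt} improved it to $W^{2,1+\eps}_{\loc}$ for a small $\eps>0$. If $\lambda=0$, even $W^{2,1}_{\loc}$ regularity fails in the plane, as shown by Mooney \cite{Mooney}. These works leave open the value of
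\[
p_n:=\sup\big\{p:\hbox{all strictly convex solutions to \eqref{eq:MA} in dimension $n$ are in }W^{2,p}_{\loc}\big\},
\]
which depends only on $n$ and $\Lambda/\lambda$. The corresponding problem for planar quasiconformal maps was solved by Astala \cite{Astala}. To our knowledge, $p_n$ has not been found for any $n\ge2$ and any $\Lambda>\lambda$.

Solutions are understood in the sense of Aleksandrov: $u$ is convex and $\lambda|E|\le|\partial u(E)|\le\Lambda|E|$ for every Borel set $E\subset\Omega$. Define
\[
p_*:=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda}.
\]
Our main result says that $p_2=p_*$, and it includes the endpoint.

\begin{thm}[Sharp Sobolev estimate]\label{thm:plane}
Let $0<\lambda<\Lambda$.
\begin{enumerate}[$(1)$]
\item Let $n=2$ and let $u$ be a bounded solution to \eqref{eq:MA}. Then $u\in W^{2,p}_{\loc}(\Omega)$ for all $1\le p<p_*$ and, for every $\Omega'\subset\subset\Omega$,
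\[
|\{x\in\Omega':|D^2u(x)|>t\}|\le Ct^{-p_*}\quad\hbox{for all}~t>0,
\]
where $C$ depends only on $\lambda$, $\Lambda$, $\Omega'$, $\Omega$ and $\|u\|_{L^\infty(\Omega)}$.
\item For every $n\ge2$, there is a strictly convex solution to \eqref{eq:MA} in $\R^n$ that is not in $W^{2,p_*}_{\loc}(\R^n)$.
\end{enumerate}
\end{thm}

For example, all planar solutions are in $W^{2,2}_{\loc}$ if and only if $\Lambda<9\lambda$.

Our method shares two tools with the approach of Stinga--Vaughan \cite{SV} to the degenerate equation $a^{ij}(x)\partial_{ij}U+|z|^{2-1/s}\partial_{zz}U=0$. They associate a convex potential to the equation, and then run two nondivergence form arguments in the geometry of the potential. One is a point-to-measure estimate, proved by sliding paraboloids as in Cabr\'e \cite{Cabre} and Savin \cite{Savin}. The other is Caffarelli's perturbation method. We use the same two arguments, but we pass from the potential to the equation.

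In the plane, this is done with the classical partial Legendre transform, see for instance \cite{DS}. In the variables $(u_1,x_2)$, the function $W=1/u_{11}$ solves the adjoint equation for
\begin{equation}\label{eq:L}
L=a\,\partial_{11}+\partial_{22},\qquad a=\det D^2u.
\end{equation}
We must therefore estimate the set where $W$ is small. By duality, this is a question about second derivatives of supersolutions for $L$.

As in \cite{SV}, the operator has a distinguished variable that appears in no mixed derivative. Sliding parabolas of opening $t$ in that variable gives, for every smooth periodic function $\phi$ on $\R^n$,
\begin{equation}\label{eq:key}
\fint(t+\phi_{11})^+(t+\Delta'\phi)^+\,dx\ge t^2,\qquad\Delta':=\partial_{22}+\dots+\partial_{nn}.
\end{equation}
A point-to-measure estimate is usually iterated with a covering lemma, and the exponent is lost in that step. We instead integrate \eqref{eq:key} over all openings against a power of $t$. For exactly one power, the terms of opposite signs cancel, and this power produces $p_*$.

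When $n\ge3$, the partial Legendre transform does not give a linear equation. However, \eqref{eq:key} still holds, and the perturbation method transfers it to \eqref{eq:MA}.

\begin{thm}[Sharp asymptotics in every dimension]\label{thm:higher}
For every $n\ge2$ there is $C=C(n)>1$ such that, if $p_*\ge C$, then
\[
\Big(1-\frac{C}{\log p_*}\Big)p_*\le p_n\le p_*.
\]
\end{thm}

Thus, as $p\to\infty$, the threshold value of $\delta$ below which $|\det D^2u-1|\le\delta$ implies $W^{2,p}_{\loc}$ regularity of strictly convex solutions is $(2+o(1))/p$, in every dimension. The standard proof of Caffarelli's theorem \cite{Figalli,Gutierrez} gains a power of $\delta$ in measure each time the Hessian grows by a fixed factor, so it gives $p$ of order $\log(1/\delta)$. We do not decide whether $p_n=p_*$ when $n\ge3$.

Let us indicate the origin of the other ingredients. In the plane, \eqref{eq:key} also follows from \v{S}ver\'ak's theorem \cite{Sverak} that the determinant, cut off outside the positive matrices, is quasiconvex on symmetric matrices. Integrating a family of elementary inequalities against a power weight is a known device in the study of Burkholder's function \cite{BM}. Lower bounds for adjoint solutions, with an unspecified exponent, go back to Bauman \cite{Bauman} and Fabes--Stroock \cite{FS}, and their link with second derivative estimates to Lin \cite{Lin}. The exponent in Proposition \ref{prop:decay} is the one conjectured by Armstrong--Silvestre--Smart \cite{ASS} for Pucci supersolutions, see also \cite{NT}. Sharp estimates of the type in Corollary \ref{cor:exp} are known by martingale methods \cite{Burkholder,Osekowski}; we include a short proof. The example in Theorem \ref{thm:plane}(2) is a staircase laminate in the sense of Faraco \cite{Faraco} and Conti--Faraco--Maggi \cite{CFM}.

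\begin{rem}[Optimal transport]
Let $f$ and $g$ be probability densities, bounded away from zero and infinity on bounded planar domains $X$ and $Y$, with $Y$ convex and $\lambda\le f(x)/g(y)\le\Lambda$. By \cite{Caffarelli-maps}, the Brenier potential solves \eqref{eq:MA} in every ball contained in $X$. Hence the optimal map is in $W^{1,p}_{\loc}(X)$ for all $p<p_*$.
\end{rem}

The plan is the following. Section \ref{sec:MA} collects the facts about \eqref{eq:MA} that we use. In Section \ref{sec:slide} we prove \eqref{eq:key} and its consequences, which are applied to adjoint solutions in Section \ref{sec:adjoint}. Theorem \ref{thm:plane} is proved in Section \ref{sec:plane}. Section \ref{sec:approx} contains the approximation lemmas needed for Theorem \ref{thm:higher}, whose proof is in Section \ref{sec:higher}.

\section{Monge--Amp\`ere setting}\label{sec:MA}

After multiplying $u$ by $(\lambda\Lambda)^{-1/(2n)}$, we can write \eqref{eq:MA} as
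\begin{equation}\label{eq:normalized}
\frac1\alpha\le\det D^2u\le\alpha,\qquad\alpha:=\sqrt{\Lambda/\lambda}=:e^\delta.
\end{equation}
From now on, a \emph{solution} is a convex Aleksandrov solution to \eqref{eq:normalized}. Note that
\begin{equation}\label{eq:pstar}
p_*=\frac{\alpha+1}{\alpha-1}=\coth\frac\delta2=\frac2\delta+O(\delta).
\end{equation}

\begin{notation}
We write $u_i=\partial_iu$ and $u_{ee}=D^2u\,e\cdot e$. For a matrix, $|X|$ is the operator norm. The torus is $\T^n=\R^n/(4\mathbb Z)^n$, and $\fint$ is the average over $\T^n$. The Hardy--Littlewood maximal operator is $\mathcal M$.
\end{notation}

\subsection{Known results}

The following facts can be found in \cite{Figalli,Gutierrez}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:limit} A locally uniform limit of solutions is a solution.
\item\label{F:plane} If $n=2$, every solution is strictly convex and $C^1$.
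\item\label{F:smooth} If $u$ is a solution in $\Omega$ and $B\subset\subset\Omega$ is a ball, then $u$ is the uniform limit in $B$ of solutions $u^k\in C^\infty(\overline B)$.
\item\label{F:Pog} Let $\delta\le1$, let $S$ be convex with $B_{1/2}\subset S\subset B_n$, and let $u\in C(\overline S)$ be a solution that is constant on $\partial S$. Let $v$ be convex, with $\det D^2v=1$ in $S$ and $v=u$ on $\partial S$. Then $|u-v|\le C(n)\delta$. Moreover, $v$ is smooth in $S$, and $|(D^2v(x))^{-1}|$ and $|D^kv(x)|$, $k\ge1$, are bounded in terms of $n$, $k$ and $\dist(x,\partial S)$.
\item\label{F:John} Let $\delta\le1$, let $u$ be a strictly convex solution and let $x_0\in\Omega$. After subtracting an affine function and making an affine rescaling that preserves \eqref{eq:normalized}, the section $S=\{u<0\}$ is compactly contained in the domain, contains $x_0$, and satisfies $B_1\subset S\subset B_n$ and $\dist(x_0,\partial S)\ge c(n)>0$.
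\end{enumerate}

For \ref{F:smooth}, one mollifies the density $f=\det D^2u$ and the boundary values, and solves the Dirichlet problem in $B$ by \cite{CNS}. If $f^k$ is the mollified density, the comparison principle and Aleksandrov's estimate give $|u^k-u|\le\sup_{\partial B}|u^k-u|+C\|f^k-f\|_{L^1(B)}^{1/n}$. Fact \ref{F:Pog} consists of the comparison principle and the estimates of Pogorelov and Calabi.

\subsection{Flatness and scaling}

For a symmetric matrix $A>0$ with $\det A=1$, set
\[
E(x_0,r,A):=\{x:A(x-x_0)\cdot(x-x_0)<r^2\}.
\]

\begin{defn}
A solution $u$ is \emph{$\sigma$-flat} on $E=E(x_0,r,A)$ if there is a quadratic polynomial $P$ with $D^2P=A$ such that $|u-P|\le\sigma r^2$ in $E$.
\end{defn}

In this case the rescaled function
\begin{equation}\label{eq:rescale}
u_E(x):=\tfrac12|x|^2+r^{-2}(u-P)(x_0+rA^{-1/2}x)
\end{equation}
is a solution in $B_1$ with $|u_E-\frac12|x|^2|\le\sigma$. Its Hessian is $A^{-1/2}D^2u\,A^{-1/2}$. If $u_E$ is $\sigma'$-flat on $E(0,\rho,A')$, then $u$ is $\sigma'$-flat on $E(x_0,\rho r,A^{1/2}A'A^{1/2})$.

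\section{Point-to-measure estimate}\label{sec:slide}

The goal of this section is the following decay estimate for supersolutions. It holds for all $n\ge2$, and here we also allow $\alpha=1$.

\begin{prop}\label{prop:decay}
Let $\alpha\ge1$, $b>0$ and $\phi\in C^\infty(\T^n)$. Assume that
\begin{equation}\label{eq:super}
a(x)(\phi_{11}-b)+(\Delta'\phi-b)\le0\quad\hbox{in}~\T^n
\end{equation}
for some function $a:\T^n\to[1/\alpha,\alpha]$. Then $\mu:=b-\min\{\phi_{11},\Delta'\phi\}$ is nonnegative and
\[
\fint\min\Big\{1,\frac\mu T\Big\}^2\le\Big(\frac{2b}{T}\Big)^{\frac2{\alpha+1}}\quad\hbox{for all}~T>0.
\]
\end{prop}

\subsection{Sliding parabolas}

\begin{lem}\label{lem:slide}
Inequality \eqref{eq:key} holds for all $\phi\in C^\infty(\T^n)$ and $t>0$.
\end{lem}

\begin{proof}
Write $x=(z,y)\in\R\times\R^{n-1}$. For each $y$, we slide the concave parabola of opening $t$ and vertex $c\in\R$ from below until it touches $\phi(\cdot,y)$. That is, we consider
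\[
\Psi(c,y):=\min_{z\in\R}\Big\{\phi(z,y)+\frac t2(z-c)^2\Big\}.
\]
Let $\mathcal C(c,y)$ be the compact set of minimizers, and define
\[
h:=(t+\Delta'\phi)^+,\qquad H(c,y):=\max_{z\in\mathcal C(c,y)}h(z,y).
\]
The function $H$ is periodic and upper semicontinuous.

First fix $c$. The function $\Psi(c,\cdot)$ is periodic, and it is semiconcave because it is a minimum of functions with uniformly bounded Hessians. Its distributional Laplacian is thus a measure on $\T^{n-1}$ with total mass zero and nonpositive singular part. By Aleksandrov's theorem, $\Psi(c,\cdot)$ is twice differentiable almost everywhere, and its pointwise Laplacian is the density of the absolutely continuous part. Hence the pointwise Laplacian has nonnegative integral. If $y$ is a point of twice differentiability and $z\in\mathcal C(c,y)$, then $\phi(z,\cdot)+\frac t2(z-c)^2$ touches $\Psi(c,\cdot)$ from above at $y$. It follows that $H(c,y)\ge t+\Delta_y\Psi(c,y)$. Integrating in $y$ and then in $c$, we get
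\begin{equation}\label{eq:H}
\fint H\ge t.
\end{equation}

Now fix $y$. The formula $V(z):=z+\phi_1(z,y)/t$ defines a smooth map of $\T$ to itself. Every $z\in\mathcal C(c,y)$ satisfies $V(z)=c$ and $V'(z)\ge0$. Since $h\ge0$, the area formula gives
\[
\int_\T H(c,y)\,dc\le\int_{\T\cap\{V'\ge0\}}h\,V'\,dz=\frac1t\int_\T h\,(t+\phi_{11})^+\,dz.
\]
We integrate in $y$ and use \eqref{eq:H}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}

Let $s=\phi_{11}-b$ and $r=\Delta'\phi-b$. By \eqref{eq:super}, we have $\min\{r,s\}=-\mu\le0$ and $\max\{r,s\}\le\alpha\mu$. Lemma \ref{lem:slide} with opening $t-b$ then gives
\[
\fint(t-\mu)^+(t+\alpha\mu)\ge\fint(t+s)^+(t+r)^+\ge t^2-2bt
\]
for $t>b$. The last inequality is trivial for $0<t\le b$. Introduce the bounded function
\[
G(\tau):=1-(1-\tau)^+(1+\alpha\tau)=
\begin{cases}
\alpha\tau^2-(\alpha-1)\tau&\hbox{if}~0\le\tau\le1\\
1&\hbox{if}~\tau\ge1.
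\end{cases}
\]
Since $G\le1$, we have shown that
\begin{equation}\label{eq:G}
\fint G(\mu/t)\le\min\{1,2b/t\}\quad\hbox{for all}~t>0.
\end{equation}
If $\alpha=1$, this is the desired estimate.

Assume that $\alpha>1$ and let $\eps=2/(\alpha+1)\in(0,1)$. We claim that, for every number $\mu\ge0$,
\begin{equation}\label{eq:identity}
\int_0^TG(\mu/t)\,t^{\eps-1}\,dt+\frac{T^\eps}{1-\eps}G(\mu/T)=\frac{T^\eps}{\eps(1-\eps)}\min\Big\{1,\frac\mu T\Big\}^2.
\end{equation}
This is clear if $\mu\ge T$. Suppose that $\tau:=\mu/T<1$. By the choice of $\eps$,
\[
\frac{\alpha}{2-\eps}=\frac1\eps\qquad\hbox{and}\qquad\frac{\alpha-1}{1-\eps}=\frac2\eps,
\]
so that
\[
\int_0^\infty G(\mu/t)\,t^{\eps-1}\,dt=\mu^\eps\Big(\frac1\eps+\frac\alpha{2-\eps}-\frac{\alpha-1}{1-\eps}\Big)=0.
\]
We may therefore replace $\int_0^T$ by $-\int_T^\infty$. The left hand side of \eqref{eq:identity} becomes
\[
T^\eps\Big(-\frac{\alpha\tau^2}{2-\eps}+\frac{(\alpha-1)\tau}{1-\eps}+\frac{\alpha\tau^2-(\alpha-1)\tau}{1-\eps}\Big)
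=\frac{\alpha T^\eps\tau^2}{(1-\eps)(2-\eps)}=\frac{T^\eps\tau^2}{\eps(1-\eps)},
\]
which proves the claim.

The proposition is trivial for $T\le2b$. For $T>2b$, we use \eqref{eq:G} to bound the average of the left hand side of \eqref{eq:identity} by
\[
\int_0^{2b}t^{\eps-1}\,dt+2b\int_{2b}^Tt^{\eps-2}\,dt+\frac{2b\,T^{\eps-1}}{1-\eps}=\frac{(2b)^\eps}{\eps(1-\eps)}.
\]
The result follows.\qed

\subsection{Exponential decay for the Laplacian}

The case $\alpha=1$ gives the linear estimate behind Theorem \ref{thm:higher}.

\begin{cor}\label{cor:exp}
Let $w\in C^\infty(\T^n)$ satisfy $\Delta w=g+c$, where $|g|\le1$ and $c$ is a constant. Then
\[
|\{x\in\T^n:|w_{11}|>R\}|\le2e^{4-2R}|\T^n|\quad\hbox{for all}~R>0.
\]
\end{cor}

\begin{proof}
Let $0\le\theta\le1$ be smooth with average $m>0$, and solve $\Delta\phi=m-\theta$ in $\T^n$. Set $\sigma=\frac12(\phi_{11}-\Delta'\phi)$. Proposition \ref{prop:decay} applies with $\alpha=1$ and $b=m/2$, and $\mu=|\sigma|+\theta/2$. Also, $\fint\sigma^2\le\frac14\fint(\Delta\phi)^2\le m/4$ by Plancherel's theorem. Hence
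\[
2\fint|\sigma|=\int_0^\infty\fint\min\Big\{1,\frac{|\sigma|}T\Big\}^2dT\le\int_0^mdT+\int_m^1\frac mT\,dT+\int_1^\infty\frac m{4T^2}\,dT.
\]
Since $\phi_{11}=\sigma+\frac12\Delta\phi$ and $\fint|\Delta\phi|\le2m$, integration by parts gives
\[
\Big|\fint\theta w_{11}\Big|=\Big|\fint\phi_{11}\,g\Big|\le\fint|\phi_{11}|\le\frac m2\log\frac1m+2m.
\]
By approximation, the bound on $\fint\theta w_{11}$ holds when $\theta$ is the characteristic function of $\{w_{11}>R\}$ or of $\{w_{11}<-R\}$. If the set is not empty, we obtain $R\le\frac12\log\frac1m+2$, that is, $m\le e^{4-2R}$.
\end{proof}

\section{Analysis of adjoint solutions}\label{sec:adjoint}

In this section $n=2$, and $L=a\,\partial_{11}+\partial_{22}$ is as in \eqref{eq:L}, with $a\in C^\infty(\overline{B_1})$ and $1/\alpha\le a\le\alpha$. Constants depend only on $\alpha>1$.

\begin{prop}\label{prop:adjoint}
Let $W\in C(B_1)$ be positive and satisfy $\int W\,L\zeta=0$ for all $\zeta\in C_c^\infty(B_1)$. Then, for every open set $E\subset B_{1/2}$,
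\begin{equation}\label{eq:Ainfty}
|E|^{\frac{\alpha+1}2}\int_{B_{1/2}}W\le C\int_EW.
\end{equation}
Consequently, for all $\tau>0$,
\begin{equation}\label{eq:sublevel}
|\{x\in B_{1/2}:W<\tau\}|\le C\bigg(\frac{\tau}{\int_{B_{1/2}}W}\bigg)^{\frac2{\alpha-1}}.
\end{equation}
\end{prop}

\begin{proof}
Let $F\subset E$ be compact and nonempty. Take $g\in C_c^\infty(E)$ with $0\le g\le1$ and $g=1$ on $F$. Let $\psi\in C^\infty(\overline{B_1})$ solve
\[
L\psi=-g\quad\hbox{in}~B_1,\qquad\psi=0\quad\hbox{on}~\partial B_1,
\]
and set $m:=\min_{\partial B_{3/4}}\psi>0$. Since $L\psi=0$ outside $B_{1/2}$, the Krylov--Safonov Harnack inequality \cite[Chapter 9]{GT} and the maximum principle give
\begin{equation}\label{eq:psi}
\psi\ge m\quad\hbox{in}~B_{3/4},\qquad\psi\le\bar m:=Cm\quad\hbox{on}~\partial B_{3/4}.
\end{equation}
We estimate $m$ from both sides.

\medskip
\noindent\underline{\bf Step 1}. We show that $m\int_{B_{1/2}}W\le2\int_EW$.

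\smallskip
The function $\chi=\psi+\frac m4(|x|^2-2)$ is negative on $\partial B_1$, is at least $m/2$ in $B_{3/4}$, and satisfies $L\chi\ge-g+m/2$. Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,0]$ and $\beta'=1$ on $[m/2,\infty)$. Then $\beta(\chi)\in C_c^\infty(B_1)$ and
\[
L(\beta(\chi))\ge\beta'(\chi)L\chi\ge-g+\frac m2\one_{B_{1/2}}.
\]
We multiply by $W$ and integrate.

\medskip
\noindent\underline{\bf Step 2}. We show that $|F|\le Cm^{2/(\alpha+1)}$.

\smallskip
By \eqref{eq:psi}, the function $\tilde\chi=\psi+16\bar m|x|^2$ is at most $10\bar m$ on $\partial B_{3/4}$, and it equals $16\bar m$ on $\partial B_1$. Let $\gamma$ be smooth and concave, equal to the identity on $(-\infty,11\bar m]$ and constant on $[15\bar m,\infty)$. Define
\[
\phi=\tilde\chi\quad\hbox{in}~B_{3/4},\qquad\phi=\gamma(\tilde\chi)\quad\hbox{in}~B_1\setminus B_{3/4}.
\]
Then $\phi$ is smooth and constant near $\partial B_1$. We extend it by that constant to $\T^2$, and we set $a=1$ outside $B_1$. Since $0\le\gamma'\le1$, $\gamma''\le0$ and $g=0$ outside $B_{1/2}$, we have $L\phi\le-g+32\bar m(a+1)$ in $\T^2$. With $b=32\bar m$, this reads
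\[
a(\phi_{11}-b)+(\phi_{22}-b)\le-g.
\]
Thus Proposition \ref{prop:decay} applies, and $\mu\ge1/(1+\alpha)$ on $F$. Taking $T=1/(1+\alpha)$ completes Step 2.

\medskip
The two steps give \eqref{eq:Ainfty} with $|F|$ in place of $|E|$, and we take the supremum over $F$. For \eqref{eq:sublevel}, choose $E=\{W<\tau\}\cap B_{1/2}$ and use $\int_EW\le\tau|E|$.
\end{proof}

\section{Proof of Theorem \ref{thm:plane}}\label{sec:plane}

\subsection{Proof of Theorem \ref{thm:plane}(1)}

We begin with an a priori estimate.

\begin{lem}\label{lem:apriori}
Let $u$ be a smooth solution in $B_1\subset\R^2$ with $|u|\le M$. Then
\[
|\{x\in B_{1/2}:|D^2u|>t\}|\le C(\alpha,M)\,t^{-p_*}\quad\hbox{for all}~t>0.
\]
\end{lem}

\begin{proof}
Since $u_{11}>0$, the map $\mathcal T(x)=(u_1(x),x_2)$ is a diffeomorphism of $B_1$ onto an open set, with Jacobian $u_{11}$. We claim that there are $\rho,\rho'>0$, depending only on $\alpha$ and $M$, such that for all $x^0\in B_{1/2}$,
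\begin{equation}\label{eq:balls}
\overline{B_\rho(\mathcal Tx^0)}\subset\mathcal T(B_1)\quad\hbox{and}\quad\mathcal T(B_{\rho'}(x^0))\subset B_{\rho/2}(\mathcal Tx^0).
\end{equation}

By \ref{F:limit}, the family of all solutions in $B_1$ bounded by $M$ is compact under locally uniform convergence. Its members are convex and $C^1$ by \ref{F:plane}, so it is compact in $C^1(\overline{B_{7/8}})$. In particular, the gradients have a common modulus of continuity there. By compactness and strict convexity, there is also $\kappa=\kappa(\alpha,M)>0$ such that
\[
u_1(x-\tfrac18e_1)+2\kappa\le u_1(x)\le u_1(x+\tfrac18e_1)-2\kappa\quad\hbox{for all}~x\in\overline{B_{3/4}}.
\]
Choose $\rho\le\min\{\kappa,1/8\}$ so that $|u_1(x_1^0,y)-u_1(x^0)|\le\kappa$ whenever $|y-x_2^0|\le\rho$. For such $y$, the function $u_1(\cdot,y)$ takes every value within distance $\kappa$ of $u_1(x^0)$. This gives the first inclusion in \eqref{eq:balls}. The second follows from the modulus of continuity.

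Write $(\xi,y)=\mathcal T(x)$ and define $v(\xi,y)=x_1\xi-u(x)$ and $a(\xi,y)=\det D^2u(x)$. Then $v_\xi=x_1$ and $v_y=-u_2$, so
\[
v_{\xi\xi}=\frac1{u_{11}}=:W,\qquad v_{yy}=-u_{22}+\frac{u_{12}^2}{u_{11}}=-aW.
\]
Therefore $(aW)_{\xi\xi}+W_{yy}=0$, and Proposition \ref{prop:adjoint} applies in $B_\rho(\mathcal Tx^0)$ after a dilation. Let $B=B_{\rho/2}(\mathcal Tx^0)$. Since $dx=W\,d\xi\,dy$, we have $\int_BW\ge|B_{\rho'}|$ by \eqref{eq:balls}. From \eqref{eq:sublevel},
\[
|\{x\in B_{\rho'}(x^0):u_{11}>t\}|\le\int_{B\cap\{W<1/t\}}W\,d\xi\,dy\le Ct^{-1-\frac2{\alpha-1}}=Ct^{-p_*}.
\]
The same holds for $u_{22}$. We conclude by covering $B_{1/2}$, since $|D^2u|\le u_{11}+u_{22}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}(1)]
By covering and scaling, we may assume that $\Omega=B_2$ and $\Omega'=B_{1/2}$. Let $u^k\to u$ in $B_1$ be given by \ref{F:smooth}. By Lemma \ref{lem:apriori}, $D^2u^k$ is bounded in $L^p(B_{1/2})$ for $1<p<p_*$, and
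\[
\int_E|D^2u^k|\le C|E|^{1-1/p_*}\quad\hbox{for all measurable}~E\subset B_{1/2}.
\]
Hence $u\in W^{2,p}(B_{1/2})$, and the last inequality holds for $u$ by weak lower semicontinuity. It remains to take $E=\{|D^2u|>t\}\cap B_{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}(2)}

Each step of the construction uses the following standard lemma.

\begin{lem}\label{lem:split}
Let $A=\theta A'+(1-\theta)A''$, where $0<\theta<1$ and $A',A''$ are symmetric matrices with $A'-A''=d\,e_i\otimes e_i$, $d\in\R$. Given a bounded open set $D$ and $\eta>0$, there are $\psi\in C_c^\infty(D)$ and an open set $D'\subset\subset D$ such that
\[
|\psi|\le\eta,\quad\dist(A+D^2\psi,[A',A''])\le\eta,\quad A+D^2\psi=A'~\hbox{in}~D',\quad|D'|\ge(1-\eta)\theta|D|.
\]
\end{lem}

\begin{proof}
Mollifying a step function of mean zero and integrating twice, we find a smooth $1$-periodic $h$ with $-\theta\le h''\le1-\theta$, and $h''=1-\theta$ on an interval of length at least $(1-\eta/2)\theta$. Let $\zeta\in C_c^\infty(D)$, $0\le\zeta\le1$, be equal to $1$ on an open set of measure at least $(1-\eta/4)|D|$. For $\psi=d\,k^{-2}\zeta(x)h(kx_i)$ we have
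\[
D^2\psi=d\,\zeta(x)h''(kx_i)\,e_i\otimes e_i+O(1/k).
\]
All the conclusions hold for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}(2)]
Let first $n=2$, and consider the open set of symmetric matrices $\mathcal K=\{X>0:1/\alpha<\det X<\alpha\}$. Set $\alpha_j=\alpha-1/j$, and fix $j_0$ such that $\alpha_j>1+1/j$ for $j\ge j_0$. Define
\[
M_j=\operatorname{diag}\Big(j,\frac1j\Big),\qquad M_j'=\operatorname{diag}\Big(j+1,\frac1j\Big).
\]
We have the two splittings
\begin{align*}
M_j&=\theta_jM_j'+(1-\theta_j)\operatorname{diag}\Big(\frac j{\alpha_j},\frac1j\Big),&1-\theta_j&=\frac1{1+j(1-1/\alpha_j)},\\
M_j'&=\theta_j'M_{j+1}+(1-\theta_j')\operatorname{diag}\Big(j+1,\frac{\alpha_j}{j+1}\Big),&1-\theta_j'&=\frac1{j(\alpha_j-1)}.
\end{align*}
The determinant ranges over $[1/\alpha_j,1+1/j]$ on the first segment and over $[1,\alpha_j]$ on the second. Thus both segments lie in $\mathcal K$. Moreover,
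\begin{equation}\label{eq:weights}
\theta_j\theta_j'=1-\frac1j\Big(\frac\alpha{\alpha-1}+\frac1{\alpha-1}\Big)+O(j^{-2})=1-\frac{p_*}j+O(j^{-2}).
\end{equation}

Start with $u^{j_0}=\frac12M_{j_0}x\cdot x$ and $D_{j_0}=B_1$. Suppose that $u^j$ is smooth, $D^2u^j\in\mathcal K$ in $\R^2$, and $D^2u^j=M_j$ in the open set $D_j$. We apply Lemma \ref{lem:split} in $D_j$ to the first splitting, and then in the resulting set to the second one. We take $\eta\le2^{-j}$ so small that the Hessian stays in $\mathcal K$. This produces $u^{j+1}$ and $D_{j+1}\subset\subset D_j$ with the same properties, and with
\[
u^{j+1}-u^j\in C_c^\infty(D_j),\qquad|u^{j+1}-u^j|\le2^{1-j},\qquad|D_{j+1}|\ge(1-2^{-j})^2\theta_j\theta_j'|D_j|.
\]
By \eqref{eq:weights}, $|D_j|\ge cj^{-p_*}$ for some $c>0$. The uniform limit $u$ of the $u^j$ is a strictly convex solution, by \ref{F:limit} and \ref{F:plane}.

Assume that $u\in W^{2,p_*}(B_1)$. Since $u-u^j$ has compact support in $D_j$, we have $\int_{D_j}u_{11}=j|D_j|$. In particular $|D_j|\to0$. On the other hand, Jensen's inequality gives
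\[
\int_{D_j}u_{11}^{p_*}\ge j^{p_*}|D_j|\ge c,
\]
which contradicts the absolute continuity of the integral.

For $n\ge3$, we add $\frac12(x_3^2+\dots+x_n^2)$ to each $u^j$ and pass to the limit.
\end{proof}

\section{Approximation lemmas}\label{sec:approx}

In the last two sections, $n\ge2$ is arbitrary, constants depend only on $n$, and $\delta=\log\alpha$ is small depending on $n$. The first lemma is the usual step of the perturbation method \cite{Caffarelli-W2p}. We need the error to be linear in $\delta$.

\begin{lem}\label{lem:step}
There are $0<\rho<1/16$, $\sigma_0>0$ and $C_0\ge1$ with the following property. Let $\sigma,\delta\le\sigma_0$ and let $u$ be a solution in $B_1$ with $|u-\frac12|x|^2|\le\sigma$. Then, for every $x_0\in B_{1/4}$, $u$ is $(\sigma/2+C_0\delta)$-flat on some ellipsoid $E(x_0,\rho,A)\subset B_{2\rho}(x_0)$ with $|A-I|\le C_0(\sigma+\delta)$.
\end{lem}

\begin{proof}
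For small $\sigma_0$, the section $S=\{u<1/4\}$ satisfies $B_{3/5}\subset S\subset B_{4/5}$. Let $v$ be as in \ref{F:Pog}. The function $v-\frac12|x|^2$ is bounded by $C(\sigma+\delta)$. It solves the linear equation in nondivergence form with coefficient matrix
\[
\int_0^1\operatorname{cof}\big(\theta D^2v+(1-\theta)I\big)\,d\theta.
\]
In $B_{1/2}$, this matrix is uniformly elliptic and smooth, with dimensional bounds. Schauder estimates give $\|v-\frac12|x|^2\|_{C^3(B_{2/5})}\le C(\sigma+\delta)$.

Let $P$ be the second order Taylor polynomial of $v$ at $x_0$ and let $A=D^2P$. Then $\det A=1$, $|A-I|\le C(\sigma+\delta)$, and $E(x_0,\rho,A)\subset B_{2\rho}(x_0)$ if $\sigma_0$ is small. In this ball,
\[
|u-P|\le C\delta+C(\sigma+\delta)\rho^3.
\]
We fix $\rho$ with $C\rho\le1/2$ and then choose $C_0$.
\end{proof}

Set $N=4C_0$, and let $\mathcal F$ be the class of smooth solutions in $B_1$ with $|u-\frac12|x|^2|\le N\delta$. For $u\in\mathcal F$ we write
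\[
u=\tfrac12|x|^2+\delta w,\qquad|w|\le N.
\]
The error made by linearizing the equation has a sign, and so it can be estimated in $L^1$.

\begin{lem}\label{lem:linear}
If $u\in\mathcal F$, then $\Delta w=g+q$, where $g$ and $q$ are smooth and
\[
|g|\le1,\qquad q\ge0,\qquad\int_{B_{3/4}}q\le C\delta.
\]
\end{lem}

\begin{proof}
Let $g=\delta^{-1}\log\det D^2u$. Then $|g|\le1$ and $\delta q=\Delta u-n-\log\det D^2u\ge0$, because $\log t\le t-1$. Hence $\Delta w\ge-1$, and the Caccioppoli inequality for $w+N$ gives
\begin{equation}\label{eq:cacc}
\int_{B_{15/16}}|\nabla w|^2\le C.
\end{equation}

If $\xi\in B_{7/8}$ and $\delta$ is small, the minimum of $u(x)-\xi\cdot x$ over $\overline{B_{15/16}}$ is attained in the interior. Thus the diffeomorphism $\nabla u$ maps $B_{15/16}$ onto a set containing $B_{7/8}$. Take $\zeta\in C_c^\infty(B_{7/8})$ with $\zeta\ge0$ and $\zeta=1$ in $B_{3/4}$. By a change of variables, Taylor's formula and \eqref{eq:cacc},
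\[
\int\zeta=\int_{B_{15/16}}\zeta(x+\delta\nabla w)\,e^{\delta g}\,dx=\int\zeta+\delta\int(\zeta g+\nabla\zeta\cdot\nabla w)+O(\delta^2).
\]
The last integral equals $-\int\zeta q$, so $\int\zeta q\le C\delta$.
\end{proof}

Fix a radial mollifier $\eta_r\ge0$ supported in $B_r$.

\begin{lem}\label{lem:maximal}
If $u\in\mathcal F$, $|e|=1$ and $R\ge0$, then
\[
\Big|\Big\{x\in B_{1/2}:\sup_{0<r<1/8}|(w*\eta_r)_{ee}(x)|>R\Big\}\Big|\le C(e^{-2R}+\delta).
\]
\end{lem}

\begin{proof}
The class $\mathcal F$ is invariant under rotations, so we may take $e=e_1$. Let $\zeta\in C_c^\infty(B_1)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $B_{3/4}$. We write $w=w'+w''+w'''$, where $w'$ is the mean zero solution to $\Delta w'=\zeta g-\fint\zeta g$ in $\T^n$, and $w''$ is the Newtonian potential with $\Delta w''=q\one_{B_{3/4}}$.

The function $w'''$ is bounded in $L^1(B_1)$, and its Laplacian in $B_{3/4}$ is a constant in $[-1,1]$. Hence $|D^2w'''|\le C'$ in $B_{5/8}$.

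The function $(w''*\eta_r)_{11}$ is the convolution of $q\one_{B_{3/4}}$ with a kernel bounded by $Cr^{-n}$. By the mean value property, this kernel agrees outside $B_r$ with the second derivative of the Newtonian kernel. Therefore $\sup_r|(w''*\eta_r)_{11}|$ is controlled by a maximal truncated Calder\'on--Zygmund operator plus $C\mathcal M$, applied to $q\one_{B_{3/4}}$. Both operators are of weak type $(1,1)$, see \cite[Chapters I and II]{Stein}. By Lemma \ref{lem:linear}, the supremum is at most $1$ outside a set of measure $C\delta$.

Finally, for $R'\ge0$, $x\in B_{1/2}$ and $r<1/8$,
\[
|(w'*\eta_r)_{11}(x)|\le R'+C\mathcal M\big((|w'_{11}|-R')^+\one_{B_1}\big)(x).
\]
Corollary \ref{cor:exp} gives $\int_{B_1}(|w'_{11}|-R')^+\le Ce^{-2R'}$. Thus the right hand side is at most $R'+1$ outside a set of measure $Ce^{-2R'}$. If $R\ge C'+2$, we take $R'=R-C'-2$. For smaller $R$ the lemma is trivial.
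\end{proof}

\section{Proof of Theorem \ref{thm:higher}}\label{sec:higher}

We follow the approximating Hessians from scale to scale and stop when they have moved by about $\frac\delta2\log\frac1\delta$. This happens on a set of measure $C\delta$. The constants lost in the covering argument then affect only the lower order term of the exponent. Define
\[
\Gamma(t):=\sup_{u\in\mathcal F,\ |e|=1}\frac{|\{x\in B_{1/4}:u_{ee}>t\}|}{|B_{1/4}|},\qquad R:=\frac12\log\frac1\delta.
\]

\begin{lem}\label{lem:recursion}
There are $C_2,C_3\ge1$ such that, with $\theta:=1+(R+C_2)\delta$,
\[
\Gamma(t)\le C_3\,\delta\,\Gamma(t/\theta)\quad\hbox{for all}~t\ge\theta.
\]
\end{lem}

\begin{proof}
Let $u\in\mathcal F$. After a rotation, it is enough to consider $u_{11}$. For a symmetric matrix $X$, let $\|X\|$ be the maximum of $|Xe\cdot e|$ over the vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i\ne j$. This is a norm, and $|X_{11}|\le\|X\|$. By Lemma \ref{lem:maximal} and the choice of $R$, the set
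\[
Z:=\Big\{y\in B_{1/2}:\sup_{0<r<1/8}\|D^2(u*\eta_r)(y)-I\|>R\delta\Big\}
\]
satisfies $|Z|\le C\delta$.

Fix $x\in B_{1/4}$. Since $N\delta/2+C_0\delta\le N\delta$, we can iterate Lemma \ref{lem:step} by means of \eqref{eq:rescale}. We obtain matrices $A_j=A_j(x)$ with $A_0=I$ such that
\begin{equation}\label{eq:increments}
|A_{j+1}-A_j|\le C\delta|A_j|\quad\hbox{and}\quad u~\hbox{is $N\delta$-flat on}~E(x,\rho^{j+1},A_{j+1}),\qquad j\ge0.
\end{equation}
Let $r_j=\rho^j/4$. If $j\ge1$ and $A_j\le2I$, then $B_{2r_j}(x)\subset E(x,\rho^j,A_j)$. Putting the derivatives on the mollifier, we deduce from flatness that
\begin{equation}\label{eq:compare}
\|D^2(u*\eta_{r_j})(y)-A_j\|\le C_1\delta\quad\hbox{for all}~y\in B_{r_j}(x).
\end{equation}

Let $k=k(x)\in\{1,2,\dots,\infty\}$ be the first index for which $\|A_k-I\|>(R+C_1)\delta$. Recall that $R\delta\to0$ as $\delta\to0$. By \eqref{eq:increments}, there is $C_2\ge2C_1$ such that, for small $\delta$,
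\begin{equation}\label{eq:stopped}
\|A_j-I\|\le(R+C_2)\delta\quad\hbox{and}\quad A_j\le2I\quad\hbox{for all finite}~j\le k.
\end{equation}
If $k=\infty$, we take $y=x$ and let $j\to\infty$ in \eqref{eq:compare} to get $u_{11}(x)\le1+(R+2C_1)\delta\le\theta$. If $k<\infty$, then \eqref{eq:compare} shows that $B_{r_k}(x)\subset Z$.

Let $t\ge\theta$. Every point of $\{u_{11}>t\}\cap B_{1/4}$ has $k(x)<\infty$. By Vitali's covering lemma, there are countably many such points $x^i$, with $k_i=k(x^i)$, for which the balls $B_{r_{k_i}/10}(x^i)$ are disjoint and the balls $B_{r_{k_i}/2}(x^i)$ cover this set. Write $A^i=A_{k_i}(x^i)$. By \eqref{eq:stopped},
\[
B_{r_{k_i}/2}(x^i)\subset E_i':=E(x^i,r_{k_i},A^i).
\]
Since $\det A^i=1$,
\begin{equation}\label{eq:cover}
\sum_i|E_i'|=10^n\sum_i|B_{r_{k_i}/10}(x^i)|\le10^n|Z|\le C\delta.
\end{equation}

Let $\tilde u\in\mathcal F$ be the rescaling \eqref{eq:rescale} of $u$ on $E(x^i,\rho^{k_i},A^i)$. Under this rescaling, $E_i'$ corresponds to $B_{1/4}$. At corresponding points,
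\[
u_{11}=(A^i)_{11}\,\tilde u_{ee}\le\theta\,\tilde u_{ee},\qquad\hbox{where}~e=\frac{(A^i)^{1/2}e_1}{|(A^i)^{1/2}e_1|},
\]
again by \eqref{eq:stopped}. Therefore $|\{u_{11}>t\}\cap E_i'|\le\Gamma(t/\theta)|E_i'|$. We sum over $i$ and use \eqref{eq:cover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
The upper bound is Theorem \ref{thm:plane}(2). For the lower bound, Lemma \ref{lem:recursion} and $\Gamma\le1$ give $\Gamma(\theta^j)\le(C_3\delta)^j$ for all $j\ge0$. Since $|D^2u|\le\Delta u$, the class $\mathcal F$ is bounded in $W^{2,p}(B_{1/4})$ whenever
\[
1<p<\bar p:=\frac{\log(1/(C_3\delta))}{\log\theta}.
\]
For small $\delta$, we deduce from \eqref{eq:pstar} that
\[
\bar p\ge\frac{\log(1/\delta)-\log C_3}{\delta\big(\frac12\log(1/\delta)+C_2\big)}\ge\Big(1-\frac C{\log p_*}\Big)p_*.
\]

It remains to show that $p_n\ge\bar p$. Let $u$ be a strictly convex solution and let $x_0\in\Omega$. We normalize as in \ref{F:John} and take $v$ as in \ref{F:Pog}. Comparing $u$ with the Taylor polynomial of $v$ at $x_0$, we see that $u$ is $C(r+\delta r^{-2})$-flat on $E(x_0,r,D^2v(x_0))$ for all $r\le c(n)$. Fix $r=r(n)$ small. Then $u$ is $\sigma_0$-flat on this ellipsoid if $\delta$ is small.

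We now iterate Lemma \ref{lem:step} at $x_0$. The flatness parameters satisfy $\sigma_{j+1}=\sigma_j/2+C_0\delta$, so they stay below $\sigma_0$ and converge to $2C_0\delta$, while the ellipsoids shrink to $x_0$. Hence $u$ is $3C_0\delta$-flat on an ellipsoid $E$ that is centered at $x_0$ and contained in a ball $B\subset\subset\Omega$.

Let $u^k\to u$ in $B$ be given by \ref{F:smooth}. For large $k$, $u^k$ is $N\delta$-flat on $E$ with the same polynomial, so $(u^k)_E\in\mathcal F$. For $1<p<\bar p$, these functions are bounded in $W^{2,p}(B_{1/4})$. Passing to the limit, we conclude that $u$ is of class $W^{2,p}$ in a neighborhood of $x_0$.
\end{proof}

\end{document}
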